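\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\makeatletter
\renewcommand\paragraph{\@startsection{paragraph}{4}%
 \z@{-\medskipamount}{-\fontdimen2\font}{\normalfont\bfseries}}
\makeatother
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}{Condition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\He}{\mathrm{He}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\acond}{\alpha_{\mathrm{cond}}}
\newcommand{\dd}{\,\mathrm d}

\title[Zero-Freeness and Counting for Symmetric Perceptrons]{Zero-Freeness and Approximate Counting\\ for Symmetric Perceptrons up to Capacity}
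\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The symmetric binary perceptron asks for $x\in\{\pm1\}^n$ with $\|Gx\|_\infty\le\kappa\sqrt n$, where $G$ is an $\alpha n\times n$ Gaussian matrix. We give a deterministic fully polynomial-time approximation scheme for the number of solutions, for every $\kappa>0$ and every density below the capacity
\[
 \alpha_c(\kappa)=\frac{\log 2}{-\log \PP(|N(0,1)|\le\kappa)}.
\]
With high probability over $G$, it achieves every relative accuracy $\eps$ in time $n^{O(1)}\eps^{-O_{\alpha,\kappa}(1)}$. The range includes densities at which stable algorithms cannot find a single solution. We also prove that the partition function has no zeros near the whole interval from infinite to zero temperature.

Both results extend to every bounded even activation function, up to its condensation threshold and without any second-moment assumption. We show that this threshold is exactly where the partition function stops being comparable to its mean.

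The proof adapts two ideas developed by Chen, Wang and Zhang for random regular graphs: small subgraph conditioning for random holomorphic functions, and truncation by exponential concentration of the planted overlap. We deduce from them that the partition function is exponentially close to its low-degree Hermite projection, which we evaluate by color coding.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The binary perceptron asks for a point of the Boolean cube that satisfies a system of random linear inequalities. It began as a model of storage in a neural network~\cite{Gar88,KM89}. Its symmetric form, introduced by Aubin, Perkins and Zdeborov\'a~\cite{APZ19}, is also an average-case discrepancy problem and a random integer program. It has become a standard test case for the gap between what exists and what can be computed.

\begin{definition}[Symmetric perceptron]
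An \emph{activation} is a bounded, even, measurable function $U:\mathbb R\to[0,\infty)$ that is not almost everywhere constant. Put $p=\int U\dd\gamma$, where $\gamma$ is the standard Gaussian measure. Let $G=(g_{ai})$ be an $m\times n$ matrix of independent standard Gaussians, with rows $g_a$. The \emph{partition function} is
\[
 Z_G=\sum_{x\in\{\pm1\}^n}\prod_{a=1}^m U(u_a(x)),\qquad u_a(x)=\frac{\langle g_a,x\rangle}{\sqrt n}.
\]
The \emph{symmetric binary perceptron} (SBP) with margin $\kappa>0$ is the case $U=\one_{[-\kappa,\kappa]}$. There $Z_G$ is the number of solutions.
\end{definition}

\paragraph{Capacity and condensation.}
Since $\E Z_G=2^np^m$, the SBP is unsatisfiable with high probability when $m/n$ tends to a limit above $\alpha_c(\kappa)=\log2/\log(1/p)$. Below this \emph{capacity} it is satisfiable~\cite{APZ19,PX21,ALS21}. For a general activation, the corresponding question is how long $Z_G$ follows its mean. We use the information-theoretic description of this threshold, as in~\cite{CKPZ18}.

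\begin{definition}[Condensation threshold]\label{def:cond}
With $L=Z_G/\E Z_G$, let
\[
 \acond(U)=\sup\bigl\{\alpha\ge0:\ \E[L\log L]=o(n)\text{ when }m=\lfloor\alpha n\rfloor\bigr\}.
\]
\end{definition}

\paragraph{Complex zeros and counting.}
Zero-free regions rule out phase transitions, and Barvinok's method~\cite{Bar16,PR17} turns them into counting algorithms. This approach has recently been carried over to random instances. Bencs, Huang, Lee, Liu and Regts treated mean-field spin glasses~\cite{BHLLR1} and the Ising antiferromagnet on random regular graphs~\cite{BHLLR2}. Chen, Wang and Zhang~\cite{CWZ26} treated the hardcore and antiferromagnetic Potts models on random regular graphs, up to replica symmetry breaking.

For the perceptron we study the polynomial
\[
 Z_G(t)=\sum_{x\in\{\pm1\}^n}\prod_{a=1}^m\bigl((1-t)p+t\,U(u_a(x))\bigr),
\]
which joins $Z_G(0)=\E Z_G$ to $Z_G(1)=Z_G$. In the SBP, each violated constraint has relative weight $(1-t)p/((1-t)p+t)$. So $t\in[0,1]$ runs through all temperatures from infinity to zero.

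\paragraph{Challenges in counting perceptron solutions.}
The usual routes to approximate counting are blocked in this model. At every positive density, typical SBP solutions are isolated, at linear distance from all others~\cite{PX21,ALS21}. El Alaoui and Gamarnik~\cite{EG25} show that neither stable algorithms nor bounded-depth circuits can sample them. Every constraint involves every variable, so the bounded-degree enumeration of~\cite{PR17} is unavailable. Finally, the activation is discontinuous, and its Hermite coefficients decay only polynomially. We address the following question.
\begin{center}
\emph{Can the solutions of the symmetric perceptron be approximately counted\\ in fully polynomial time, all the way to capacity?}
\end{center}

\subsection{Our Results}
We show that they can. Write $\mathcal N_\zeta$ for the open $\zeta$-neighborhood of $[0,1]$ in $\mathbb C$.

Running times count arithmetic operations and comparisons on real numbers. The algorithm may query $p$, the values of $U$, and the Hermite coefficients of $U$. For the SBP the same guarantees hold on a Turing machine (Remark~\ref{rem:bits}).

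\subsubsection{Zero-freeness and approximate counting}

\paragraph{Symmetric binary perceptron.}
We allow $m$ and $\kappa$ to depend on $n$. For fixed $A_0,\delta_0>0$, we assume that
\begin{equation}\label{eq:regime}
 1\le m\le A_0n\qquad\text{and}\qquad \E Z_G\ge2^{\delta_0n}.
\end{equation}
This covers $m=\lfloor\alpha n\rfloor$ for every fixed $\kappa>0$ and $0<\alpha<\alpha_c(\kappa)$.

\begin{theorem}[Zero-free region for the SBP]\label{thm:sbp-zero}
Under~\eqref{eq:regime}, there is $\zeta=\zeta(A_0,\delta_0)>0$ such that, with probability $1-o(1)$, the polynomial $Z_G(t)$ has no zero in $\mathcal N_\zeta$.
\end{theorem}

\begin{theorem}[Approximate counting for the SBP]\label{thm:sbp-count}
Under~\eqref{eq:regime}, there is a deterministic algorithm that takes $G$, $\kappa$ and $\eps\in(0,1)$ and outputs a number $\widehat Z$ in time $O(n^{C_*}\eps^{-C})$. Here $C_*$ is an absolute constant and $C=C(A_0,\delta_0)$. With probability $1-o(1)$ over $G$,
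\[
 (1-\eps)Z_G\le\widehat Z\le(1+\eps)Z_G\qquad\text{for all }\eps\in(0,1)\text{ simultaneously.}
\]
\end{theorem}

To our knowledge, no fully polynomial scheme, deterministic or randomized, was known at any fixed positive density. The closest result is due to Abbe, Li and Sly~\cite{ALS21}. For matrices with $\pm1$ entries, they show that $\log L$ is approximated by a combination of short-cycle statistics. This determines $Z_G$ up to a factor $1+o(1)$, but gives no scheme with running time polynomial in $1/\eps$.

It is useful to compare with the search problem. As $\kappa\to0$, the capacity is of order $1/\log(1/\kappa)$. Efficient search algorithms reach densities of order $\kappa^2$~\cite{BS20}, and stable algorithms fail from order $\kappa^2\log(1/\kappa)$ onward~\cite{GKPX22}. Theorem~\ref{thm:sbp-count} applies throughout this gap. Assumption~\eqref{eq:regime} also holds when $m/n$ and $\kappa$ are polynomially small in $n$. This includes parameters at which Vafa and Vaikuntanathan~\cite{VV25} derive the hardness of search from worst-case lattice assumptions.

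\paragraph{General activations.}
The next theorem assumes nothing about the second moment of $Z_G$.

\begin{theorem}[Zero-freeness and counting up to condensation]\label{thm:general}
Fix an activation $U$ and $0<\alpha<\acond(U)$, and let $m=\lfloor\alpha n\rfloor$. Then the conclusions of Theorems~\ref{thm:sbp-zero} and~\ref{thm:sbp-count} hold, with $\zeta$ and $C$ depending on $U$ and $\alpha$.
\end{theorem}

\subsubsection{Charting the annealed phase}
Along the way we show that $\acond$ is the exact limit of the range in which $Z_G$ is comparable to its mean. Put
\[
 \theta=\alpha\Bigl(\frac1p\int u^2U(u)\dd\gamma(u)-1\Bigr)^2 .
\]

\begin{theorem}[Charting the annealed phase]\label{thm:chart}
Fix an activation $U$ and $\alpha>0$, and let $m=\lfloor\alpha n\rfloor$.
\begin{enumerate}
\item If $\alpha<\acond(U)$, then $\theta<1$, and $\log L$ converges in distribution to $N(-\sigma^2/2,\sigma^2)$ with $\sigma^2=-\frac12\log(1-\theta)$.
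\item If $\alpha>\acond(U)$, then $L\to0$ in probability along a subsequence.
\item Always $\acond(U)>0$. For the SBP, $\acond=\alpha_c(\kappa)$.
\end{enumerate}
\end{theorem}

By Le Cam's first lemma, part~(1) makes the planted and unplanted models mutually contiguous. For the SBP, the lognormal limit and contiguity were established in~\cite{ALS21} with $\pm1$ entries. The new content here is that they hold for every activation, up to the exact threshold.

\subsection{Related Work}

\paragraph{The perceptron.}
The critical window of the SBP is studied in~\cite{Alt23,SS23}. Algorithms that find atypical solutions appear in~\cite{ALS22}, and barriers to finding isolated ones in~\cite{GHLS26}. We use one result about the SBP as an input: the second-moment inequality verified in~\cite{ALS21} (Fact~\ref{fact:als}). It is not needed for Theorem~\ref{thm:general}.

\paragraph{Lifting moment arguments to the complex plane.}
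Small subgraph conditioning is due to Robinson and Wormald~\cite{RW94}, and a related cycle expansion for the Sherrington--Kirkpatrick (SK) model to Aizenman, Lebowitz and Ruelle~\cite{ALR87}. Bordenave, Chafa\"\i{} and Garc\'\i a-Zelada~\cite{BCG22} located the zeros of random characteristic polynomials by combining tightness with limits of Taylor coefficients. Chen, Wang and Zhang~\cite{CWZ26} brought tightness to partition functions, under the name \emph{reinforced small subgraph conditioning}. They combined it with a truncation based on exponential planted overlap concentration; a similar truncation appears in~\cite{BHLLR2}. These two ideas are the starting point of this paper.

\paragraph{Low-degree expansions and color coding.}
Our local moment estimates follow the familiar comparison between low-degree norms and small overlaps~\cite{BEH22}. Color coding is due to Alon, Yuster and Zwick~\cite{AYZ95}. Separating branching vertices from degree-two paths, and summing the paths by color coding, is the basis of recent counting algorithms for the SK and $p$-spin models~\cite{HLMM26,SZ26,Wu26}. We follow that design in Section~\ref{sec:count}. Mossel, Sly and Sohn~\cite{MSS25} relate recovery to testing in sparse planted models, and the proof of Lemma~\ref{lem:overlap} is in the same spirit.

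\section{Technical Overview and Organization}

The proof has three components. They meet at one statement, Condition~\ref{cond:low} below: $L$ is within $e^{-\Omega(D)}$ of its projection onto polynomials of degree $D$ in the entries of $G$.

\begin{enumerate}
\item \emph{Reinforced small subgraph conditioning (Section~\ref{sec:rssc}).} The low-degree part of $Z_G(t)/\E Z_G$ has bounded second moment on a disk of radius greater than $1$. It is therefore tight as a random holomorphic function, and its limit can be identified at $t=0$. The limit is the exponential of a Gaussian series, so it has no zeros. This gives zero-freeness. It also gives the lower bound on $L$ that converts additive error into relative error.

\item \emph{Planted overlap concentration and truncation (Section~\ref{sec:chart}).} In~\cite{CWZ26}, exponential overlap concentration is derived from a variational condition by pinning spins. We derive it directly from Definition~\ref{def:cond}, using the spare constraints available below $\acond$ as a test. We then discard the instances on which $L$ is exponentially large. Hypercontractivity shows that this barely changes the low-degree projection.

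\item \emph{Evaluating the projection (Section~\ref{sec:count}).} The projection is a sum over bipartite multigraphs with even degrees. Each vertex of degree at least four costs a factor $D/n$ in squared norm. So we may keep only $O(D/\log(n/D))$ such vertices, and enumerating their locations takes time $e^{O(D)}$. What remains consists of paths and cycles.
\end{enumerate}

\subsection{Preliminaries}

\paragraph{Notation.}
Norms $\|\cdot\|_q$ of functions of $G$ refer to the Gaussian law $\PP$. All estimates are for sufficiently large $n$. Let $\He_k$ be the monic Hermite polynomials and $h_k=\He_k/\sqrt{k!}$. Put
\[
 \psi=U/p=\sum_k\psi_kh_k,\qquad \Phi(y)=\sum_k\psi_k^2y^k,\qquad \theta_n=\frac{2m\psi_2^2}{n}.
\]
Then $\psi_0=1$, and $\psi_k=0$ for odd $k$. For standard Gaussians $\xi,\xi'$ with correlation $y$, we have $\E\psi(\xi)\psi(\xi')=\Phi(y)$. If $U$ is fixed and $m=\lfloor\alpha n\rfloor$, then $\theta_n\to\theta$. We write
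\[
 F(t)=\frac{Z_G(t)}{\E Z_G}=2^{-n}\sum_x\prod_a\bigl(1-t+t\psi(u_a(x))\bigr),\qquad L=F(1).
\]

The \emph{overlap} of two configurations is $\rho(x,x')=\langle x,x'\rangle/n$. A bare $\rho$ denotes the overlap of two independent uniform configurations. Let
\[
 I(y)=\tfrac{1+y}2\log(1+y)+\tfrac{1-y}2\log(1-y),
\]
so that $y^2/2\le I(y)\le y^2/2+y^4$ on $[-1,1]$. We use the standard bounds
\begin{equation}\label{eq:rho}
 \PP(\rho=y)\le e^{-nI(y)},\qquad \PP(|\rho|>\eta)\le2e^{-n\eta^2/2},\qquad \E e^{(1-\delta)n\rho^2/2}\le\delta^{-1/2}.
\end{equation}

\paragraph{The multigraph expansion.}
View $\Gamma\in\mathbb Z_{\ge0}^{m\times n}$ as a bipartite multigraph on the set $V$ of rows and columns. Let $e(\Gamma)$ be its number of edges, and $r(\Gamma)$ its number of non-isolated rows. A vertex is \emph{branching} if its degree is at least four, and $s(\Gamma)$ is the number of branching vertices.

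The functions $h_\Gamma=\prod_{a,i}h_{\Gamma_{ai}}(g_{ai})$ form an orthonormal basis of $L^2(\PP)$. For a unit vector $v$ we have $h_k(\langle g,v\rangle)=\sum_{|\nu|=k}\sqrt{k!/\nu!}\,v^\nu h_\nu(g)$. Apply this to each row and average over $x$. With $k_a$ the degree of row $a$, we obtain
\begin{equation}\label{eq:expansion}
 F(t)=\sum_\Gamma t^{r(\Gamma)}c_\Gamma h_\Gamma,\qquad
 c_\Gamma=\one\{\text{all column degrees are even}\}\prod_a\psi_{k_a}\sqrt{\frac{k_a!\,n^{-k_a}}{\prod_i\Gamma_{ai}!}} .
\end{equation}
Only multigraphs with all degrees even contribute. Let $L_{\le D}=\sum_{e(\Gamma)\le D}c_\Gamma h_\Gamma$, and let $b_k\ge0$ be the coefficient of $y^k$ in $\Phi(y)^m$.

For fixed row degrees with sum $k$, the squared square-root factors in~\eqref{eq:expansion} are the probabilities obtained by attaching each of the $k$ edges to an independent uniform column. All column degrees are then even with probability $\E\rho^k$. Hence
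\begin{equation}\label{eq:Nk}
 N_k:=\sum_{e(\Gamma)=k}c_\Gamma^2=b_k\,\E\rho^k,\qquad \E L^2=\E\Phi(\rho)^m .
\end{equation}

\paragraph{Two conditions.}
Sections~\ref{sec:rssc} and~\ref{sec:count} use only the following conditions, in which $m$ and $\psi$ may depend on $n$. The constants in those sections depend only on the constants below.

\begin{condition}[Strict local stability]\label{cond:local}
There are constants $A\ge1$, $\delta,\eta\in(0,1)$ and $R\in(1,1/\eta]$ such that $m\le An$, $\psi_k^2\le A$ for all $k$, and
\[
 \Phi(Ry)^m\le e^{(1-\delta)ny^2/2}\qquad\text{for }|y|\le\eta .
\]
\end{condition}

\begin{condition}[Low-degree approximation]\label{cond:low}
There are constants $C,c>0$ such that $\|L-L_{\le D}\|_1\le Ce^{-cD}$ for all integers $0\le D\le cn$.
\end{condition}

Letting $y\to0$ in Condition~\ref{cond:local} gives $\theta_nR^2\le1-\delta$. Condition~\ref{cond:low} remains true when $c$ is decreased.

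\section{Reinforced Small Subgraph Conditioning}\label{sec:rssc}

\begin{theorem}[Zero-freeness under the two conditions]\label{thm:rssc}
Assume Conditions~\ref{cond:local} and~\ref{cond:low}. There is $\zeta>0$ such that, with probability $1-o(1)$,
\[
 |F(t)|\ge1/\log n\qquad\text{for all }t\in\mathcal N_\zeta .
\]
If $\theta_n\to\theta$, then $\log L$ converges in distribution to $N(-\sigma^2/2,\sigma^2)$, where $\sigma^2=-\frac12\log(1-\theta)$.
\end{theorem}

\subsection{Local Moments and Branching Vertices}

\begin{lemma}[Local moments]\label{lem:local}
Under Condition~\ref{cond:local}, there is $c_0>0$ such that
\begin{align}
 \E\bigl[\Phi(\rho)^m;|\rho|\le\eta\bigr]&\le\|L_{\le D}\|_2^2+\delta^{-1/2}R^{-D}\qquad(D\ge0),\label{eq:central}\\
 \sum_{k\le c_0n}R^kN_k&\le\delta^{-1/2}+1.\label{eq:weighted}
\end{align}
\end{lemma}

\begin{proof}
Only even $k$ occur, so all terms below are nonnegative. By Condition~\ref{cond:local} and~\eqref{eq:rho},
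\begin{equation}\label{eq:Rcentral}
 \sum_kR^kb_k\,\E[\rho^k;|\rho|\le\eta]=\E\bigl[\Phi(R\rho)^m;|\rho|\le\eta\bigr]\le\delta^{-1/2}.
\end{equation}
Expand the left side of~\eqref{eq:central} in $k$. Bounding the terms $k\le D$ by~\eqref{eq:Nk} and the others by~\eqref{eq:Rcentral} proves~\eqref{eq:central}.

For~\eqref{eq:weighted}, it remains to bound the contribution of $|\rho|>\eta$. It is at most
\[
 2e^{-n\eta^2/2}\sum_{k\le c_0n}R^kb_k\le2e^{-n\eta^2/2}(2R/\eta)^{c_0n}\,\Phi(\eta/2)^m .
\]
Condition~\ref{cond:local} gives $\Phi(\eta/2)^m\le e^{n\eta^2/8}$. So the bound is $o(1)$ once $c_0\log(2R/\eta)\le\eta^2/8$.
\end{proof}

\begin{lemma}[Cost of branching]\label{lem:branch}
Under Condition~\ref{cond:local}, put $C_0=2e^{A^2+2}$. For $1\le k\le n$,
\[
 \sum_{e(\Gamma)=k}c_\Gamma^2\,(n/k)^{s(\Gamma)}\le C_0^k .
\]
\end{lemma}

\begin{proof}
Put $\lambda=n/k$. As in the derivation of~\eqref{eq:Nk}, the sum factors as $S_{\rm row}S_{\rm col}$, where
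\[
 S_{\rm row}=[y^k]\Bigl(1+\psi_2^2y^2+\lambda\sum_{j\ge2}\psi_{2j}^2y^{2j}\Bigr)^m,\qquad
 S_{\rm col}=\frac{k!}{n^k}\,[y^k]\Bigl(1+\frac{y^2}2+\lambda\sum_{j\ge2}\frac{y^{2j}}{(2j)!}\Bigr)^n .
\]
A series $f$ with nonnegative coefficients satisfies $[y^k]f\le y^{-k}f(y)$ for $y>0$. Taking $y^2=k/(4n)$ gives
\[
 S_{\rm row}\le y^{-k}\exp\bigl(A^2n(y^2+2\lambda y^4)\bigr)\le(4n/k)^{k/2}e^{A^2k}.
\]
Taking $y^2=k/n$ gives
\[
 S_{\rm col}\le(k/n)^ky^{-k}\exp\bigl(n(y^2+\lambda y^4)\bigr)=(k/n)^{k/2}e^{2k}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rssc}}
Assume $c\le c_0$, and put $D_*=\lfloor cn\rfloor$ and
\[
 F^*(t)=\sum_{e(\Gamma)\le D_*}t^{r(\Gamma)}c_\Gamma h_\Gamma=\sum_jf_jt^j .
\]
It suffices to prove the theorem along subsequences on which $\theta_n$ converges. Call the limit $\theta$, so that $\theta R^2<1$.

\paragraph{Step 1: Continuation from the real interval.}
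For $t\in[0,1]$, let $\mathcal T_t$ be the Markov operator that keeps each row with probability $t$ and otherwise resamples it. It is a contraction on $L^1(\PP)$, and $\mathcal T_th_\Gamma=t^{r(\Gamma)}h_\Gamma$. The polynomial $\Delta=F-F^*$ has degree at most $m$, and
\[
 \E|\Delta(t)|=\|\mathcal T_t(L-L_{\le D_*})\|_1\le Ce^{-cD_*}\qquad(0\le t\le1).
\]
Expand $\Delta(t)=\sum_{j\le m}a_jT_j(2t-1)$ in Chebyshev polynomials. The integral formula for the coefficients gives $\E|a_j|\le2Ce^{-cD_*}$.

Put $\varrho=e^{c^2/(2A)}$. On the filled Bernstein ellipse with parameter $\varrho$, which is a neighborhood of $[-1,1]$, we have $|T_j|\le\varrho^j$. Choose $\zeta>0$ so that the closure $K$ of $\mathcal N_\zeta$ lies in $\{|t|<R\}$ and is mapped into this ellipse by $t\mapsto2t-1$. Since $\varrho^m\le e^{c^2n/2}$,
\begin{equation}\label{eq:Delta}
 \E\sup_K|F-F^*|\le2C(m+1)e^{-cD_*+c^2n/2}=o(1).
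\end{equation}

\paragraph{Step 2: Tightness.}
Every contributing $\Gamma$ has $2r(\Gamma)\le e(\Gamma)$. By~\eqref{eq:weighted},
\[
 \E\sum_jf_j^2R^{2j}\le\sum_{k\le D_*}R^kN_k=O(1).
\]
For each $M$, the power series with $\sum_j|f_j|^2R^{2j}\le M$ are locally uniformly bounded on $\{|t|<R\}$. By Montel's theorem and Markov's inequality, $F^*$ is tight in the space of holomorphic functions on this disk, with locally uniform convergence.

\paragraph{Step 3: Identification of the limit.}
Let $\xi_1,\xi_2,\dots$ be independent standard Gaussians, and define
\[
 W(t)=(1-\theta t^2)^{1/4}\exp\Bigl(\sum_{\ell\ge1}\frac{(\sqrt\theta\,t)^\ell}{\sqrt{2\ell}}\,\xi_\ell\Bigr).
\]
Almost surely, $W$ is holomorphic and nowhere zero on $\{|t|<R\}$. The exponent has covariance $-\frac12\log(1-\theta tt')$. So, as formal power series,
\begin{equation}\label{eq:Wmom}
 \E\prod_{i=1}^qW(t_i)=\prod_{i<j}(1-\theta t_it_j)^{-1/2}.
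\end{equation}

We compare $F^*$ with
\[
 \widetilde F(t)=2^{-n}\sum_x\prod_a\bigl(1+t\psi_2h_2(u_a(x))\bigr)=\sum_j\tilde f_jt^j .
\]
This is the part of~\eqref{eq:expansion} with no branching row. For fixed $j$ and large $n$, the difference $f_j-\tilde f_j$ involves only multigraphs with $e(\Gamma)\le D_*$ and $s(\Gamma)\ge1$. For any fixed $D$, Lemmas~\ref{lem:local} and~\ref{lem:branch} give
\[
 \|f_j-\tilde f_j\|_2^2\le O(R^{-D})+\sum_{k\le D}C_0^k\,\frac kn .
\]
Letting $n\to\infty$ and then $D\to\infty$ shows that $f_j-\tilde f_j\to0$ in $L^2$.

Now fix $q$. Let $x^1,\dots,x^q$ be independent uniform configurations, with overlaps $\rho_{ij}$. By Wick's formula, $\E_G\prod_{i\in B}h_2(u_1(x^i))$ is a homogeneous polynomial $P_B$ of degree $|B|$ in the overlaps $\rho_{ij}$, $i\ne j$. It vanishes if $|B|=1$ and equals $\rho_{ij}^2$ if $B=\{i,j\}$. Since the rows are independent,
\[
 \E\prod_{i=1}^q\widetilde F(t_i)=\E\Bigl(1+\psi_2^2\sum_{i<j}t_it_j\rho_{ij}^2+\sum_{|B|\ge3}\psi_2^{|B|}P_B\prod_{i\in B}t_i\Bigr)^m .
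\]
The variables $\sqrt n\rho_{ij}$, $i<j$, converge jointly and with all moments to independent standard Gaussians $Y_{ij}$.

Extract the coefficient of a fixed monomial in $t_1,\dots,t_q$. Since $m\le An$ and $\psi_2$ is bounded, the terms that use some $|B|\ge3$ contribute $O(n^{-1/2})$. Also $\binom mk(\psi_2^2/n)^k\to(\theta/2)^k/k!$ for each $k$. So the coefficient converges to the corresponding one in
\[
 \E\exp\Bigl(\frac\theta2\sum_{i<j}t_it_jY_{ij}^2\Bigr)=\prod_{i<j}(1-\theta t_it_j)^{-1/2}.
\]
By~\eqref{eq:Wmom}, all joint moments of the $\tilde f_j$ converge to those of the Taylor coefficients of $W$.

The coefficients of the formal logarithm of $\widetilde F$ are fixed polynomials in the $\tilde f_j$. Their joint moments therefore converge to those of the coefficients of $\log W$. The latter are jointly Gaussian, so we have convergence in distribution. Exponentiating, $(\tilde f_j)_j$ and hence $(f_j)_j$ converge in finite-dimensional distributions to the coefficients of $W$.

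\paragraph{Step 4: Conclusion.}
By Steps 2 and 3, $F^*$ converges in distribution to $W$ as a random holomorphic function. By~\eqref{eq:Delta}, $\min_K|F|$ converges in distribution to $\min_K|W|$, which is positive almost surely. Likewise $L=F(1)$ converges in distribution to $W(1)$, whose logarithm is $N(-\sigma^2/2,\sigma^2)$. \qed

\section{Charting the Annealed Phase}\label{sec:chart}

In this section we verify Conditions~\ref{cond:local} and~\ref{cond:low}, first for the SBP and then for a general activation.

\subsection{The Second-Moment Regime and the SBP}

\begin{lemma}\label{lem:second}
Suppose that $m\le An$, that $\psi_k^2\le A$ for all $k$, and that for some $\delta_0>0$,
\[
 m\log\Phi(y)\le(1-\delta_0)\,nI(y)\qquad(0\le y\le1).
\]
Then Conditions~\ref{cond:local} and~\ref{cond:low} hold with constants depending only on $A$ and $\delta_0$, and $\E L^2=O(1)$.
\end{lemma}

\begin{proof}
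Since $I(y)\le y^2/2+y^4$, Condition~\ref{cond:local} holds with $\delta=\delta_0/2$ when $R-1$ and $\eta$ are small enough. By~\eqref{eq:rho},
\[
 \E[\Phi(\rho)^m;|\rho|>\eta]\le(n+1)e^{-\delta_0nI(\eta)}.
\]
Together with~\eqref{eq:Nk} and~\eqref{eq:central}, this gives
\[
 \|L-L_{\le D}\|_2^2=\E\Phi(\rho)^m-\|L_{\le D}\|_2^2\le\delta^{-1/2}R^{-D}+(n+1)e^{-\delta_0nI(\eta)} .
\]
Condition~\ref{cond:low} follows, and $D=0$ gives $\E L^2=O(1)$.
\end{proof}

The next fact is the analytic input to the second-moment calculation for the SBP. It was obtained in~\cite{APZ19} under a numerical hypothesis and verified unconditionally by Abbe, Li and Sly~\cite{ALS21}; see also~\cite{Alt23}.

\begin{fact}\label{fact:als}
Let $q_\kappa(y)=\PP(|\xi|\le\kappa,|\xi'|\le\kappa)$ for standard Gaussians $\xi,\xi'$ with correlation $y$. For every $\kappa>0$ and $0<\alpha<\alpha_c(\kappa)$, the function $\alpha\log q_\kappa(y)-I(y)$ attains its maximum over $[-1,1]$ at $y=0$.
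\end{fact}

\begin{proposition}\label{prop:sbp}
Under~\eqref{eq:regime}, the SBP satisfies Conditions~\ref{cond:local} and~\ref{cond:low} with constants depending only on $A_0$ and $\delta_0$, and $\E L^2=O(1)$.
\end{proposition}

\begin{proof}
Here $\Phi=q_\kappa/p^2$. Letting $\alpha\uparrow\alpha_c(\kappa)$ in Fact~\ref{fact:als} gives, for every $\kappa$,
\[
 \log\Phi(y)\le\frac{\log(1/p)}{\log2}\,I(y).
\]
By~\eqref{eq:regime}, $m\log(1/p)\le(1-\delta_0)n\log2$. The inequality $|h_k(u)|\le e^{u^2/4}$ of Indritz~\cite{Ind61} gives
\[
 |\psi_k|\le\E\bigl[e^{\xi^2/4}\bigm||\xi|\le\kappa\bigr]\le\E e^{\xi^2/4}=\sqrt2 .
\]
So Lemma~\ref{lem:second} applies with $A=\max\{A_0,2\}$.
\end{proof}

\subsection{Exponential Concentration of the Planted Overlap}
For the rest of this section, $U$ is fixed and $m=\lfloor\alpha n\rfloor$.

In the \emph{planted model} $\QQ$, a uniform configuration $x^*$ is drawn first. The rows are then drawn independently, with density $\psi(\langle g,x^*\rangle/\sqrt n)$ relative to the standard Gaussian law. The marginal law of $G$ has density $L$ relative to $\PP$. Given $G$, the law of $x^*$ is the \emph{Gibbs measure} $\mu_G(x)\propto\prod_a\psi(u_a(x))$. When $L=0$, we let $\mu_G$ be uniform.

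The quantity $\E[L\log L]=\E_\QQ\log L$ is the relative entropy between the two laws of $G$, so it is nondecreasing in $m$. It is therefore $o(n)$ for every $\alpha<\acond$. Flipping the signs of columns shows that the law of $F(t)$ under $\QQ$ given $x^*$ does not depend on $x^*$.

\begin{lemma}[Planted upper tail]\label{lem:tail}
If $\alpha<\acond$, then for every $b>0$ there is $c'>0$ with $\QQ(L>e^{bn})\le e^{-c'n}$.
\end{lemma}

\begin{proof}
Choose $t\in(0,1)$ with $\alpha\log(1/t)\le b/2$. Since $t\psi\le1-t+t\psi$, we have $L\le e^{bn/2}F(t)$. Jensen's inequality gives $\E_\QQ\log(F(t)/L)\le\log\E F(t)=0$. Hence $\E_\QQ\log F(t)\le\E_\QQ\log L=o(n)$.

Given $x^*$, the rows are independent. Changing one row changes $\log F(t)$ by at most $\log(\|\psi\|_\infty/(1-t))$. The bounded differences inequality now gives $\QQ(\log F(t)>bn/2)\le e^{-c'n}$.
\end{proof}

\begin{lemma}[Exponential overlap bound]\label{lem:overlap}
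If $\alpha<\acond$, then for every $\eta\in(0,1)$ there is $c_1>0$ with
\[
 \E_\QQ\Bigl[\mu_G^{\otimes2}\bigl(|\rho(x,x')|>\eta\bigr)\Bigr]\le e^{-c_1n}.
\]
\end{lemma}

\begin{proof}
Fix $\alpha'\in(\alpha,\acond)$. Consider the model with $m'=\lfloor\alpha'n\rfloor$ rows, and let $L'$ be its normalized partition function. Let $G$ consist of the first $m$ rows, and sample $x\sim\mu_G$ with fresh randomness. Extend $\PP$ and $\QQ$ to include $x$. The law of the $m'$ rows and $x$ under $\QQ$ still has density $L'$ relative to $\PP$.

Since $\psi$ is not constant, $\Phi(\eta)>1$. Define the event
\[
 H=\Bigl\{\frac1{m'-m}\sum_{m<a\le m'}\psi(u_a(x))\ge\frac{1+\Phi(\eta)}2\Bigr\}.
\]
Under $\PP$, given $(G,x)$, the summands are independent and bounded, with mean $1$. Hoeffding's inequality gives $\PP(H)\le e^{-2bn}$ for some $b>0$. By Lemma~\ref{lem:tail} at density $\alpha'$,
\[
 \QQ(H)\le\QQ(L'>e^{bn})+e^{bn}\PP(H)\le e^{-c'n}+e^{-bn}.
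\]

Under $\QQ$, given $(x^*,G,x)$, the summands are independent and bounded, with mean $\Phi(\rho(x^*,x))$. This mean is at least $\Phi(\eta)$ when $|\rho(x^*,x)|>\eta$. In that case $H$ has conditional probability at least $1/2$. Therefore
\[
 \QQ\bigl(|\rho(x^*,x)|>\eta\bigr)\le2\QQ(H).
\]
Under $\QQ$ and given $G$, the configurations $x^*$ and $x$ are independent samples from $\mu_G$. This proves the lemma.
\end{proof}

\subsection{Strict Local Stability}
We use two facts about an $m\times n$ matrix with independent centered Gaussian rows, where $m/n\to\alpha$.
\begin{itemize}
\item Suppose the covariance is the identity. The largest singular value exceeds $\sqrt m+\sqrt n+w$ with probability at most $e^{-w^2/2}$. If $m\ge n$, the smallest is below $\sqrt m-\sqrt n-w$ with probability at most $e^{-w^2/2}$~\cite{DS01}.
\item Suppose the covariance has one eigenvalue $1+\beta>0$, all others equal $1$, and $\alpha\beta^2>1$. Then the square of the largest (if $\beta>0$) or smallest (if $\beta<0$) singular value, divided by $m$, converges in probability to $(1+\beta)(1+1/(\alpha\beta))$~\cite{BS06}.
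\end{itemize}
In the second case, the limit lies outside the closed interval with endpoints $(1\pm\alpha^{-1/2})^2$. Note that $\beta<0$ forces $\alpha>1$ there.

\begin{lemma}\label{lem:ks}
If $\alpha<\acond$, then $\theta<1$ and Condition~\ref{cond:local} holds.
\end{lemma}

\begin{proof}
Put $\beta=\sqrt2\psi_2=\int u^2\psi\dd\gamma-1>-1$, so that $\theta=\alpha\beta^2$. We first show that $\theta>1$ implies $\E[L\log L]=\Omega(n)$.

Under $\QQ$, write $G=uv^{\mathsf T}+G_\perp$ with $v=x^*/\sqrt n$. The entries of $u$ are independent with law $\psi\dd\gamma$. Given $x^*$, the matrix $G_\perp$ is independent of $u$, and its rows are standard Gaussian in $v^\perp$.

The law of $G_\perp$ is invariant under left multiplication by orthogonal matrices. So the law of the singular values of $G$ depends on $u$ only through $\|u\|$. Rescaling $u$ moves each singular value by at most the change in $\|u\|$. Since $\|u\|^2/m\to1+\beta$ in probability, the extreme singular values divided by $\sqrt m$ have the same limits as in the Gaussian spiked model.

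The two facts above thus give an event $H$ with $\QQ(H)\to1$ and $\PP(H)\le e^{-\Omega(n)}$. Hence
\[
 \E[L\log L]\ge\QQ(H)\log\frac1{\PP(H)}-\log2=\Omega(n).
\]
Applying this at some $\alpha'\in(\alpha,\acond)$ gives $\alpha'\beta^2\le1$, so $\theta<1$.

Finally, $\psi_k^2\le\Phi(1)<\infty$, and $\log\Phi(y)\le\psi_2^2y^2+\Phi(1)y^4$ for $|y|\le1$. Since $2\alpha\psi_2^2<1$, Condition~\ref{cond:local} holds when $\delta$, $R-1$ and $\eta$ are small enough.
\end{proof}

\subsection{Truncation to Typical Instances}

\begin{proposition}\label{prop:trunc}
If $\alpha<\acond$, then Condition~\ref{cond:low} holds.
\end{proposition}

\begin{proof}
Take $\delta,\eta,R$ from Lemma~\ref{lem:ks}, $c_0$ from Lemma~\ref{lem:local}, and $c_1$ from Lemma~\ref{lem:overlap}. Define
\[
 \mathcal E=\{L\le e^{c_1n/2}\},\qquad \bar L=L\one_{\mathcal E}.
\]
By Lemma~\ref{lem:tail}, $\|L-\bar L\|_1=\QQ(\mathcal E^c)\le e^{-c_2n}$ for some $c_2>0$. Fix $D\le c_0n/2$ and write $\Pi=L_{\le D}$.

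Expand $L^2$ as a sum over pairs of configurations. The pairs with $|\rho(x,x')|\le\eta$ have total expectation $\E[\Phi(\rho)^m;|\rho|\le\eta]$, and dropping $\one_{\mathcal E}$ only increases their contribution. The other pairs sum to $L^2\mu_G^{\otimes2}(|\rho(x,x')|>\eta)$. On $\mathcal E$, we bound one factor $L$ by $e^{c_1n/2}$ and use the other to pass to $\QQ$. Lemma~\ref{lem:overlap} and~\eqref{eq:central} give
\begin{equation}\label{eq:barL}
 \E\bar L^2\le\|\Pi\|_2^2+\delta^{-1/2}R^{-D}+e^{-c_1n/2}.
\end{equation}

Next, $\E[\bar L\Pi]=\|\Pi\|_2^2-\E_\QQ[\Pi\one_{\mathcal E^c}]$. The polynomial $\Pi^2$ has degree at most $2D$. Gaussian hypercontractivity~\cite{Jan97} gives $\|\Pi\|_4\le3^{D/2}\|\Pi\|_2$. Using~\eqref{eq:weighted},
\[
 \E_\QQ\Pi^2=\E[L_{\le2D}\Pi^2]\le\|L_{\le2D}\|_2\|\Pi\|_4^2=O(3^D).
\]
By Cauchy--Schwarz, $|\E_\QQ[\Pi\one_{\mathcal E^c}]|=O(3^{D/2}e^{-c_2n/2})$. Combining this with~\eqref{eq:barL},
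\[
 \|\bar L-\Pi\|_2^2\le\delta^{-1/2}R^{-D}+e^{-c_1n/2}+O\bigl(3^{D/2}e^{-c_2n/2}\bigr).
\]
For a small enough $c>0$ and all $D\le cn$, the right side is $O(e^{-2cD})$. The bound on $\|L-\bar L\|_1$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:chart}}
Part~(1) follows from Lemma~\ref{lem:ks}, Proposition~\ref{prop:trunc} and Theorem~\ref{thm:rssc}.

For part~(2), there is $b>0$ such that $\E_\QQ\log L\ge2bn$ along a subsequence. Let $L^{(a)}$ be the normalized partition function with row $a$ removed. When $L^{(a)}>0$, the ratio $X=L/L^{(a)}$ lies in $[0,\|\psi\|_\infty]$. So
\[
 \E_\QQ\log^2X=\E\bigl[L^{(a)}X\log^2X\bigr]=O(1).
\]
The Efron--Stein inequality, applied given $x^*$, yields $\operatorname{Var}_\QQ(\log L)=O(n)$. Thus $\QQ(L\le e^{bn})\to0$ along the subsequence. For each $w>0$,
\[
 \PP(L>w)\le w^{-1}\QQ(L\le e^{bn})+\PP(L>e^{bn})\to0 .
\]

For part~(3), we use $\E[L\log L]\le\log\E L^2$. Since $\log\Phi(y)\le\Phi(1)y^2\le2\Phi(1)I(y)$, Lemma~\ref{lem:second} applies for small $\alpha$. Hence $\acond>0$. For the SBP, Proposition~\ref{prop:sbp} gives $\acond\ge\alpha_c(\kappa)$. Conversely, under $\QQ$ the planted solution forces $L\ge2^{-n}p^{-m}$. So $\E[L\log L]=\Omega(n)$ when $\alpha>\alpha_c(\kappa)$. \qed

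\section{Approximate Counting}\label{sec:count}

\begin{theorem}[Additive approximation]\label{thm:additive}
Assume Conditions~\ref{cond:local} and~\ref{cond:low}. There is $c_*\in(0,1)$ such that, for every integer $1\le D\le c_*n$, a deterministic algorithm computes a number $\widehat L_D$ with
\[
 \|L-\widehat L_D\|_1=O(e^{-c_*D}).
\]
Its running time is $e^{O(D)}n^{O(1)}$, and the exponent of $n$ is an absolute constant.
\end{theorem}

\subsection{Discarding Multigraphs with Many Branching Vertices}
Put $C_1=\log C_0+2$, and take $c_*\le\min\{c,c_0,e^{-C_1}\}$. Define
\[
 s=\Bigl\lfloor\frac{C_1D}{\log(n/D)}\Bigr\rfloor\le D,\qquad
 \mathcal F=\{\Gamma:e(\Gamma)\le D,\ s(\Gamma)\le s\},\qquad
 L_{\mathcal F}=\sum_{\Gamma\in\mathcal F}c_\Gamma h_\Gamma .
\]
By Lemma~\ref{lem:branch},
\begin{equation}\label{eq:prune}
 \|L_{\le D}-L_{\mathcal F}\|_2^2\le DC_0^D(D/n)^{s+1}\le DC_0^De^{-C_1D}\le e^{-D}.
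\end{equation}

Write $\Lambda=\log(n/D)\ge C_1$ and $\bar s=C_1D/\Lambda$. Since $n/\bar s\le e^{2\Lambda}$, the number of sets $S\subseteq V$ with $|S|\le s$ is at most
\begin{equation}\label{eq:sets}
 \Bigl(\frac{e(A+1)n}{\bar s}\Bigr)^{\bar s}\le\exp\Bigl(\frac{C_1D}\Lambda\bigl(\log(e(A+1))+2\Lambda\bigr)\Bigr)=e^{O(D)} .
\end{equation}

\subsection{Balanced Colorings}
A uniform coloring $\chi:V\to[D]$ is injective on a given set of size $j\le D$ with probability
\[
 \pi_j=\frac{D(D-1)\cdots(D-j+1)}{D^j}\ge e^{-D}.
\]
For colorings $\chi_1,\dots,\chi_J$ and a set $X\subseteq V$ with $|X|\le D$, put
\[
 w(X)=\frac1{J\pi_{|X|}}\sum_{l=1}^J\one\{\chi_l\text{ is injective on }X\}.
\]
The \emph{type} of $X$ records its number of rows and its number of columns. Let $\Psi$ be the sum, over all types of size at most $D$, of the average of $(w(X)-1)^2$ over the sets of that type.

\begin{lemma}\label{lem:colorings}
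For $J=64^D$, colorings with $\Psi\le e^{-D}$ can be constructed deterministically in time $e^{O(D)}n^{O(1)}$.
\end{lemma}

\begin{proof}
For independent uniform colorings, $w(X)$ has mean $1$ and variance at most $e^D/J$. So $\E\Psi\le(D+1)^2e^D/J\le e^{-D}$. Fix the values $\chi_l(v)$ one at a time, never increasing the conditional expectation of $\Psi$.

To compute that expectation, expand the square. For each pair $l,l'$, possibly equal, and each type, we need the expected number of sets of that type on which both $\chi_l$ and $\chi_{l'}$ are injective. Given the values fixed so far, the colors of different vertices are independent. Consider
\[
 \prod_{v\in V}\Bigl(1+y_v\sum_{j,j'\in[D]}\PP\bigl(\chi_l(v)=j,\ \chi_{l'}(v)=j'\bigr)\,t_jt'_{j'}\Bigr)\quad\text{modulo all }t_j^2\text{ and }(t'_j)^2,
\]
where the probabilities are conditional, and $y_v$ is a variable $y_{\rm row}$ or $y_{\rm col}$ according to the side of $v$. The required number is the sum of the coefficients with the given degrees in $y_{\rm row}$ and $y_{\rm col}$. The product has at most $4^D(D+1)^2$ coefficients, so it can be expanded within the stated time.
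\end{proof}

Let $X(\Gamma)$ be the set of vertices of degree two in $\Gamma$, so that $|X(\Gamma)|\le e(\Gamma)$. Our estimator is
\[
 \widehat L_D=\sum_{\Gamma\in\mathcal F}w(X(\Gamma))\,c_\Gamma h_\Gamma .
\]
The colorings do not depend on $G$. Both $\mathcal F$ and $c_\Gamma^2$ are invariant under permutations of the rows and of the columns. Hence the sum of $c_\Gamma^2$ over $\Gamma\in\mathcal F$ with $X(\Gamma)=X$ depends only on the type of $X$. By orthogonality and~\eqref{eq:weighted},
\begin{equation}\label{eq:colorerr}
 \|\widehat L_D-L_{\mathcal F}\|_2^2=\sum_{\Gamma\in\mathcal F}c_\Gamma^2\bigl(w(X(\Gamma))-1\bigr)^2\le\Psi\sum_{\Gamma\in\mathcal F}c_\Gamma^2=O(e^{-D}).
\end{equation}

\subsection{Summing Paths and Cycles}

\begin{lemma}\label{lem:dp}
Given the colorings, $\widehat L_D$ can be evaluated exactly in time $e^{O(D)}n^{O(1)}$.
\end{lemma}

\begin{proof}
Put $M_k=\int\psi\,\He_k\dd\gamma$. Define $\omega_v(k)=M_kn^{-k/2}$ if $v$ is a row, and $\omega_v(k)=\one\{k\text{ even}\}$ if $v$ is a column. By~\eqref{eq:expansion},
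\begin{equation}\label{eq:weight}
 c_\Gamma h_\Gamma=\prod_{v\in V}\omega_v(\deg v)\prod_{a,i}\frac{\He_{\Gamma_{ai}}(g_{ai})}{\Gamma_{ai}!}.
\end{equation}
By~\eqref{eq:sets} and the choice of $J$, it suffices to handle one coloring $\chi$ and one set $S$ of branching vertices, with $|S|\le s$.

Suppose that every vertex of $\Gamma$ outside $S$ has degree zero or two. Then the edges not contained in $S$ split uniquely into \emph{strands}. A strand is either a cycle that avoids $S$, or a path with both ends in $S$ and a nonempty interior outside $S$. The two ends of a path may coincide. A double edge counts as a cycle or a path of length two. Distinct strands share no vertex outside $S$.

We work in the commutative algebra generated by $t_1,\dots,t_D$, $(x_v)_{v\in S}$ and $z$. The relations are $t_j^2=0$, $z^{D+1}=0$, and the vanishing of all monomials of degree above $2D$ in the $x_v$. Its dimension is at most $2^D\binom{2D+s}{s}(D+1)=e^{O(D)}$.

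Put $\tau_v=\omega_v(2)\,t_{\chi(v)}$ and $x_v=0$ for $v\notin S$, and put $\tau_v=0$ for $v\in S$. Let $T=\operatorname{diag}(\tau_v)$, and let $B$ be the symmetric $V\times V$ matrix with off-diagonal blocks $G$ and $G^{\mathsf T}$. Define
\[
 \Sigma=\frac12\sum_{k=1}^Dz^{k+1}\,x^{\mathsf T}(BT)^kBx+\sum_{k=2}^D\frac{z^k}{2k}\operatorname{tr}(BT)^k-\frac{z^2}2\sum_{a,i}\bigl(\tau_a\tau_i+x_a^2\tau_i+\tau_ax_i^2\bigr).
\]

We claim that $\Sigma$ is the sum of the weights of all strands. The weight of a strand is the product of its edge factors in~\eqref{eq:weight}, a factor $z$ per edge, a factor $\tau_v$ per vertex outside $S$, and a factor $x_v$ per end.

Indeed, a walk that repeats a vertex outside $S$ contributes zero, since $\tau_v^2=0$. A path other than a double edge arises from two walks in the first sum. A cycle of length $k\ge4$ arises from $2k$ closed walks in the second. A double edge receives the edge factor $g_{ai}^2/2$ from the first two sums. The last sum corrects this to $(g_{ai}^2-1)/2=\He_2(g_{ai})/2!$. This proves the claim.

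Every strand weight squares to zero, so $\exp\Sigma$ is the product over strands of one plus the weight. Consider
\[
 \Xi=\exp(\Sigma)\prod_{\substack{a,i\in S\\ a\text{ row},\ i\text{ column}}}\ \sum_{k=0}^D\frac{\He_k(g_{ai})}{k!}\,(zx_ax_i)^k .
\]
Its expansion has one term for each $\Gamma$ with at most $D$ edges whose vertices outside $S$ have degree zero or two, those of degree two having distinct colors. The term is the product~\eqref{eq:weight} without the factors $\omega_v$ for $v\in S$, multiplied by
\[
 z^{e(\Gamma)}\prod_{v\notin S,\ \deg v=2}t_{\chi(v)}\prod_{v\in S}x_v^{\deg v}.
\]
Apply to $\Xi$ the linear map
\[
 z^k\prod_{j\in Q}t_j\prod_{v\in S}x_v^{k_v}\ \longmapsto\ \frac1{\pi_{|Q|}}\prod_{v\in S}\omega_v(k_v)\,\one\{k_v\ge4\}\qquad(Q\subseteq[D]).
\]
The result is the sum of $c_\Gamma h_\Gamma/\pi_{|X(\Gamma)|}$ over those $\Gamma\in\mathcal F$ whose set of branching vertices is exactly $S$ and for which $\chi$ is injective on $X(\Gamma)$. Summing over $S$ and averaging over the colorings gives $\widehat L_D$.

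Since $\Sigma^{D+1}=0$, computing $\Xi$ takes $n^{O(1)}$ operations in the algebra. Each costs $e^{O(D)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
The error bound follows from Condition~\ref{cond:low}, \eqref{eq:prune} and~\eqref{eq:colorerr}. The running time follows from Lemmas~\ref{lem:colorings} and~\ref{lem:dp}.
\end{proof}

\subsection{Proofs of the Main Zero-Free and Counting Results}

\begin{proof}[Proof of Theorems~\ref{thm:sbp-zero}, \ref{thm:sbp-count} and~\ref{thm:general}]
Conditions~\ref{cond:local} and~\ref{cond:low} hold for the SBP by Proposition~\ref{prop:sbp}. They hold for a general activation by Lemma~\ref{lem:ks} and Proposition~\ref{prop:trunc}. Theorem~\ref{thm:rssc} gives the zero-free regions, and it shows that $L\ge1/\log n$ with probability $1-o(1)$.

Given $\eps$, put
\[
 D=\Bigl\lceil\frac2{c_*}\log\frac{\log n}\eps\Bigr\rceil .
\]
If $D>c_*n$, compute $Z_G$ by exhaustive summation, in time $2^nn^{O(1)}\le e^{O(D)}n^{O(1)}$. Otherwise output $\widehat Z=2^np^m\widehat L_D$. In both cases the running time is $(\eps^{-1}\log n)^{O(1)}$ times an absolute power of $n$. This is $O(n^{C_*}\eps^{-C})$.

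By Theorem~\ref{thm:additive} and Markov's inequality,
\[
 \PP\bigl(|L-\widehat L_D|>e^{-c_*D/2}\bigr)=O(e^{-c_*D/2}).
\]
Sum this over all integers $D$ with $(2/c_*)\log\log n\le D\le c_*n$. The total is $O(1/\log n)$. So with probability $1-o(1)$, for every $\eps$ that does not trigger exhaustive summation,
\[
 |L-\widehat L_D|\le\eps/\log n\le\eps L .\qedhere
\]
\end{proof}

\begin{remark}[Bit complexity]\label{rem:bits}
Consider the SBP with rational $\kappa$, and let $\varphi$ be the Gaussian density. For even $k\ge2$ we have $M_k=-2\He_{k-1}(\kappa)\varphi(\kappa)/p$. Also $p\ge2^{-n}$ under~\eqref{eq:regime}. So $p$ and the $M_k$ can be computed to polynomially many bits in polynomial time.

The estimator is a polynomial with rational coefficients in the $g_{ai}$ and the $M_k$. On the high-probability event $\max|g_{ai}|\le n$, its gradient is at most $e^{O(n\log n)}$. Rounding these inputs to $n^2$ binary places changes it by $o(e^{-n})$, and the rest of the computation is exact rational arithmetic.

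The same rounding affects exhaustive summation only if some $|\langle g_a,x\rangle|$ is within $n2^{-n^2}$ of $\kappa\sqrt n$. By a union bound, this has probability $o(1)$. Hence Theorem~\ref{thm:sbp-count} holds on a Turing machine, with a further factor polynomial in $n$ and the bit length of $\kappa$.
\end{remark}

\section{Conclusions and Open Problems}

For every symmetric perceptron with a bounded activation and Gaussian disorder, the partition function is zero-free near $[0,1]$ and can be approximated in fully polynomial time below the condensation threshold. For the symmetric binary perceptron, this is the whole interior of the satisfiable regime. The following questions remain.
\begin{itemize}
\item Is there such a scheme for the half-space perceptron? There $\psi_1\ne0$, so trees enter the expansion~\eqref{eq:expansion} and Condition~\ref{cond:local} fails. One would presumably have to expand around a solution of the TAP equations.
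\item Does Theorem~\ref{thm:sbp-count} hold for matrices with $\pm1$ entries? Our moment estimates use the exact Gaussian identity~\eqref{eq:Nk}.
\item How does the best exponent of $1/\eps$ behave as $\alpha\uparrow\alpha_c(\kappa)$? Our exponent is not uniform in this limit, and we make no claim inside the critical window.
\end{itemize}

\end{document}
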